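\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{On elliptic surfaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\IIs}{\mathrm{II}^*}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\begin{abstract}
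Theorems of Abrashkin, Fontaine and Schr\"oer show that no smooth
projective surface over the integers has Kodaira dimension zero. We
treat Kodaira dimension one and exclude every configuration of multiple
fibres except one: there must be exactly two, of multiplicities $2$ and
$3$. It follows that a smooth projective surface over the integers is
simply connected unless it is of general type.
\end{abstract}
\maketitle

\section{Introduction}

This note extends Schr\"oer's theorem \cite{Sch} that there is no
Enriques surface over the integers to all but one of the infinitely many
families of surfaces of Kodaira dimension one.

By a \emph{surface over $\Z$} we mean a connected smooth projective
$\Z$-scheme $\cX$ of relative dimension two. The problem of finding the
smooth projective $\Z$-schemes goes back to Shafarevich and Grothendieck
\cite[p.~242]{Mazur}, and surfaces are the first open case. Abrashkin
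\cite{Abrashkin} and Fontaine \cite{Fontaine2} proved that the generic
fibre of $\cX$ has $p_g=q=0$. Using this and Schr\"oer's theorem,
Bernasconi, Martin and Patakfalvi \cite[Theorem 1.1]{BMP} showed that
$\cX$ is obtained by blowing up sections of one of the following:
\begin{itemize}
\item the plane $\bP^2_\Z$, or a $\bP^1$-bundle over $\bP^1_\Z$;
\item a minimal surface over $\Z$ of Kodaira dimension one;
\item a minimal surface over $\Z$ of general type.
\end{itemize}
They ask whether the last two cases occur. The case of elliptic surfaces
is also raised in the introduction of \cite{Sch}.

A complex surface of Kodaira dimension one with $p_g=q=0$ has a unique
elliptic fibration, with base $\bP^1$. We call the list
$(m_1,\dots,m_r)$ of multiplicities of its multiple fibres the
\emph{type} of the surface. Over $\C$, every list with
$\sum(1-1/m_i)>1$ occurs, and the fundamental group is usually infinite.
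As far as we know, no restriction on the type of a surface over $\Z$ has
been found before.

\begin{theorem}\label{main}
If the generic fibre of a surface over $\Z$ has Kodaira dimension one,
then it has type $(2,3)$.
\end{theorem}

Whether a smooth projective $\Z$-scheme can have a complex fibre that is
not simply connected is an open question. Surfaces of type $(2,3)$ are
simply connected by a theorem of Dolgachev \cite{Dolgachev}. Theorem
\ref{main} and the list above therefore answer the question for all
surfaces that are not of general type.

\begin{corollary}
Let $\cX$ be a surface over $\Z$ whose generic fibre is not of general
type. Then $\cX(\C)$ is a rational surface or a blow-up of a Dolgachev
surface of type $(2,3)$. In particular it is simply connected.
\end{corollary}

We do not decide whether type $(2,3)$ occurs, so the existence question
of \cite{BMP} in Kodaira dimension one remains open for this one family.

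From \cite{Sch} we take the strategy of proving that the Picard scheme
is constant and then counting points in the fibres over $\F_2$.
Schr\"oer's proof goes on to compare different genus one fibrations of
the same surface, which cannot be done here because the fibration is
unique. We use three other arguments instead. Restricting line bundles
to the multiple fibres leaves only a few configurations. Some of these
do not lift to $\Z/4$, a phenomenon known for the exceptional Enriques
surfaces \cite{ES,Sch2}. The others, apart from those of type $(2,3)$,
violate the reciprocity law for the Brauer group of $\F_2(t)$.

\section{The multiple fibres}\label{fibres}

We begin with two facts about line bundles that hold in every
characteristic. Let $S$ be a minimal surface of Kodaira dimension one
over an algebraically closed field, with $H^1(\cO_S)=H^2(\cO_S)=0$. Let
$f\colon S\to\bP^1$ be its genus one fibration, which may be
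quasi-elliptic, and let $F$ be the class of a fibre.

We write each fibre as $mC$, where the coefficients of $C$ are coprime.
Words such as smooth or additive refer to $C$. Since $H^1(\cO_S)=0$, the
sheaf $R^1f_*\cO_S$ is torsion-free. By \cite{BM} all fibres are then
tame, the bundle $N_C=\cO_C(C)$ has order exactly $m$, and
\[
K_S=-F+\sum_{i=1}^r(m_i-1)C_i ,
\]
where the $m_iC_i$ are the multiple fibres. In particular $r\ge2$ and
the type is not $(2,2)$. A line bundle is \emph{vertical} if it is
trivial on the generic fibre, that is, if it comes from a divisor
supported in fibres.

\begin{lemma}\label{vertical}
Let $L$ be a line bundle with $L\cdot F=0$. Suppose that $L^2=0$, or
that $L^2=-2$ and $L|_C$ is a power of $N_C$ for some fibre $mC$. Then
$L$ is vertical.
\end{lemma}

\begin{proof}
Otherwise $f_*L=0$ and $R^1f_*L$ is torsion, of length
$-\chi(L)=-1-L^2/2$. This is absurd if $L^2=0$. In the second case we
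may twist by a multiple of $C$ and assume that $L|_C$ is trivial. Then
$R^1f_*L$ surjects onto $H^1(\cO_C)\ne0$, although its length is zero.
\end{proof}

Let $A(S)\subset\Pic S$ be the group of classes that are numerically
rational multiples of $K_S$, and let $A^+(S)$ be the monoid of effective
classes in it.

\begin{lemma}\label{monoid}
Every element of $A(S)$ is uniquely of the form $nF+\sum a_iC_i$ with
$0\le a_i<m_i$. For $L\in A(S)$, exactly one of $L$ and $K_S-L$ is
effective. The monoid $A^+(S)$ determines the type of $S$.
\end{lemma}

\begin{proof}
An element $L$ of $A(S)$ is vertical by Lemma \ref{vertical}, and it has
degree zero on all fibre components. By Zariski's lemma it has the
stated form. Then $f_*L=\cO(n)$, so $L$ is effective exactly when
$n\ge0$, and $L$ is trivial only if $n$ and the $a_i$ vanish. This gives
uniqueness. The second assertion follows from
\[
K_S-L=(-1-n)F+\sum(m_i-1-a_i)C_i .
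\]
Finally, the $C_i$ are the indecomposable elements of $A^+(S)$, and
$m_i$ is the least $m>0$ such that $mC_i-C_j$ is effective for $j\ne i$.
\end{proof}

\section{The Picard scheme over $\Z$}\label{picard}

Let $\cX$ be as in Theorem \ref{main}. By \cite{BMP} we may assume that
its canonical class is nef on all fibres. Every geometric fibre is then
minimal of Kodaira dimension one, with $b_1=0$ and $\chi(\cO)=1$. Put
$X=\cX_{\overline\Q}$. Since $p_g(X)=q(X)=0$ and $K_X^2=0$, the lattice
$\Num X$ is unimodular of rank $10$.

\begin{proposition}\label{constant}
The groups $H^1(\cO)$ and $H^2(\cO)$ vanish on every fibre of $\cX$, and
$\Pic_{\cX/\Z}$ is a constant group scheme.
\end{proposition}

\begin{proof}
The group scheme $G=\Pic^\tau_{\cX/\Z}$ is finite because $b_1=0$. It is
enough to prove that $G$ is \'etale. Its Lie algebra $H^1(\cO)$ then
vanishes on each fibre, and so does $H^2(\cO)$. Constancy follows from
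Minkowski's theorem; see \cite[\S2.3]{BMP}.

The scheme $G$ is flat, by an argument familiar from Enriques surfaces
\cite{EHS}. At a geometric point of characteristic $p$, its completed
local ring is a quotient of $W(\overline\F_p)[[x_1,\dots,x_h]]$ by $h$
equations, where $h=h^1(\cO)=h^2(\cO)$. This ring is Artinian modulo
$p$, so the equations and $p$ form a regular sequence. It remains to
show that each primary part $G_\ell$ is \'etale at $\ell$.

We first note that $G$ contains no $\mu_\ell$. By
\cite[Proposition 6.2.1]{Raynaud1}, such a subgroup would give a section
of $R^1g_*(\Z/\ell)$ that is non-zero on $X$, where $g$ is the structure
map of $\cX$. Class field theory gives $H^2(\Spec\Z,\Z/\ell)=0$, so this
section would come from an \'etale cover of $\cX$. That cover would be a
surface over $\Z$ with $\chi(\cO)=\ell$, contradicting $p_g=0$.

Suppose $\ell=3$. A finite flat commutative $3$-group scheme over $\Z$
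is the direct sum of a constant and a diagonalizable one
\cite[Th\'eor\`eme B]{Fontaine1}. So $G_3$ is constant.

Suppose $\ell=2$. We recall the standard argument. The field generated
by the points of a finite flat commutative group scheme over $\Z$ killed
by $2$ is unramified at odd primes and has root discriminant less than
$4$ \cite[Th\'eor\`eme A]{Fontaine1}. Its degree is therefore at most
$5$ \cite{Odlyzko}. So it is abelian, and its degree is a power of $2$
by the Kronecker--Weber theorem. Hence $G_2$ has a filtration with
quotients of order $2$, and these are $\Z/2$ or $\mu_2$ by \cite{TO}. An
extension
\[
0\to\Z/2\to H\to\mu_2\to0
\]
is split over $\Z_2$ by its connected component. The Galois action on
$H(\overline\Q)$ is thus unramified at all primes, hence trivial, and so
$H$ contains $\mu_2$. Any quotient $\mu_2$ in the filtration could
therefore be moved to the bottom. So there is none, and $G_2$ is
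\'etale.

Suppose $\ell\ge5$. By Lemma \ref{monoid}, $G(\overline\Q)$ is the
kernel of the map
\[
\bigoplus_i(\Z/m_i)\,C_i\to\Q/\Z,\qquad C_i\mapsto1/m_i .
\]
The Galois group permutes the $C_i$, so the source is self-dual. The set
of non-trivial characters of tame inertia at $\ell$ that occur in
$G_\ell(\overline\Q)$ is therefore closed under inversion. By
\cite[Corollaire 3.4.4]{Raynaud2}, each of these characters is
$\theta^{\sum e_j\ell^j}$ with $e_0,\dots,e_{n-1}\in\{0,1\}$, where
$\theta$ is a fundamental character of a common level $n$. The product
of two of them has exponent strictly between $0$ and $\ell^n-1$, so it
is not trivial. The set must be empty. Over $W(\overline\F_\ell)$, the
simple subquotients of $G_\ell$ thus have generic fibre $\Z/\ell$, and
they are \'etale because $\ell>2$ \cite{TO}.
\end{proof}

\begin{corollary}\label{same-type}
For each prime $p$, specialization is an isomorphism
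$\Pic X\to\Pic\cX_{\overline\F_p}$, and every class in the target is
defined over $\F_p$. The surfaces $X$ and $\cX_{\overline\F_p}$ have the
same type.
\end{corollary}

\begin{proof}
The first sentence follows from Proposition \ref{constant} and
$\Br\F_p=0$. Specialization preserves intersection numbers, the
canonical class and effectivity. Applying this to $L$ and $K_X-L$, we
see from Lemma \ref{monoid} that it identifies the two monoids $A^+$,
and hence the two types.
\end{proof}

\section{The reduction modulo $2$}\label{mod2}

From now on $Y$ is a smooth projective surface over $\F_2$ with the
following properties. The surface $\overline Y=Y_{\overline\F_2}$ is as
in section \ref{fibres}, we have $\Pic Y=\Pic\overline Y$, and $\Num Y$
is unimodular of rank $10$. By section \ref{picard}, $\cX_{\F_2}$ is
such a surface.

Since $b_2=10$, the Lefschetz formula gives
$\#Y(\F_2)=1+10\cdot2+4=25$. The fibration is defined over $\F_2$, and so
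is every effective divisor that does not move. Hence all multiple fibres
and all reducible fibres lie over the three points of $\bP^1(\F_2)$, and
their components are defined over $\F_2$. If $mC$ is a fibre over one of
these points and has $n$ components, then the possibilities are as
follows; compare \cite[\S3]{Sch}.
\[
\begin{array}{l|c|c}
C & \#C(\F_2) & \#\Pic^0(C)\\ \hline
\text{smooth} & d\in\{1,\dots,5\} & d\\
\text{split }\mathrm I_n & 2n & 1\\
\text{non-split }\mathrm I_n,\ n\le2 & 2n+2 & 3\\
\text{additive} & 2n+1 & 2
\end{array}
\]
Here $\Pic^0(C)$ is the group of line bundles over $\F_2$ of degree zero
on each component. It is cyclic, and $N_C$ is an element of order $m$.
So for a multiple fibre $N_C$ generates $\Pic^0(C)$, unless $m=2$ and
$C$ is smooth with four points. In that case we call the fibre
\emph{special}.

Let $\Lambda$ be the quotient of $F^\perp\subset\Num Y$ by its radical.
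It is even, unimodular and negative definite of rank $8$, so it is the
lattice $E_8$. The components of each fibre span a root lattice
$\Lambda_C\subset\Lambda$. These are mutually orthogonal, and we write
$V$ for their sum.

\begin{lemma}\label{roots}
Let $mC$ be a multiple fibre. If it is not special, then $V$ contains
every root of $\Lambda$ orthogonal to $\Lambda_C$. If it is special,
then $V$ has rank $8$.
\end{lemma}

\begin{proof}
By Lemma \ref{monoid}, restriction to $C$ induces a homomorphism
$\Lambda_C^\perp\to\Pic^0(C)/\langle N_C\rangle$. The roots in its
kernel lie in $V$ by Lemma \ref{vertical}. In the first case the target
is trivial. In the second we have a homomorphism $E_8\to\Z/2$, and the
roots in its kernel form a system $E_8$, $E_7+A_1$ or $D_8$.
\end{proof}

\begin{proposition}\label{no-e8}
If $Y$ has no fibre of type $\IIs$, then it has exactly two multiple
fibres: a double fibre of type $\mathrm{III}^*$ and a non-split triple
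fibre of type $\mathrm I_2$.
\end{proposition}

\begin{proof}
An irreducible root system in $V$ lies in a single $\Lambda_C$. So by
Lemma \ref{roots} each multiple fibre is reducible or special. By the
table, it is an additive double fibre, a special fibre, or a triple
fibre of non-split type $\mathrm I_2$.

Suppose there is a triple fibre. Then $V$ contains $A_1^\perp=E_7$, so
another fibre has type $\mathrm{III}^*$. The third rational fibre is
irreducible with $25-6-17=2$ points, and so it is not multiple. Since
$r\ge2$, we have the stated configuration.

Otherwise the type is $(2,2,2)$. As $25$ is odd, either one or three of
the multiple fibres are additive. If one is, it has $25-4-4=17$ points
and $V$ has rank $7$, contradicting Lemma \ref{roots}. If all three are,
they have $11$ components in total, so their root lattices have positive
ranks adding up to $8$. The smallest is $A_1$ or $A_2$. By Lemma
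\ref{roots} another then contains $E_7$ or $E_6$ respectively, and the
ranks add up to at least $9$. This is a contradiction.
\end{proof}

A fibre of type $\IIs$ leaves very few possibilities for the Jacobian.
Put $\K=\F_2(t)$.

\begin{lemma}\label{jacobian}
Let $S\to\bP^1$ be a relatively minimal genus one fibration over $\F_2$
with smooth generic fibre and $\chi(\cO_S)=1$. Suppose the fibre over
$\infty$ is a multiple of $\IIs$. Then the Jacobian $E/\K$ of the
generic fibre has an equation $\sigma(x,y)=t$, where $\sigma=0$ is a
Weierstrass cubic over $\F_2$. We have $E(\K)=0$ and $\Sha(E)=0$. The
reduced fibres of $S$ over $0$ and $1$ have the same Kodaira types and
numbers of points as the cubics $\sigma=0$ and $\sigma=1$. Moreover:
\begin{enumerate}
\item if $E$ is ordinary, then one of these fibres is nodal and the
other is smooth, and the numbers of points are $(4,2)$ or $(2,4)$;
\item if $E$ is supersingular, then both are smooth, and the numbers of
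points are $\{3,3\}$ or $\{1,5\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimal model $J$ of $E$ has the same Kodaira types as $S$
\cite[Theorem 6.6]{LLR}. The two generic fibres have the same
$\ell$-adic $H^1$, whose inertia invariants give the $H^1$ of the closed
fibres. This proves the assertion about numbers of points. It also shows
that $J$ and $S$ have the same Euler number, so $\chi(\cO_J)=1$.

Thus $E$ has a Weierstrass equation with $\deg a_i\le i$. By Tate's
algorithm at $\infty$, we can make $a_1,\dots,a_4$ constant and $a_6$ of
degree one. This is the stated form. The group $E(\K)$ vanishes because
$E_8$ is unimodular of rank $8$. The surface $J$ contains the affine
plane, so $\Sha(E)\cong\Br J=0$ by \cite[\S\S4, 7]{Brauer}.

If $a_1=1$, we may write the equation as $y^2+xy=x^3+ax^2+t+c$ with
$a,c\in\F_2$. If $a_1=0$, then $a_3=1$. In both cases the remaining
assertions are read off from the equation.
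\end{proof}

An elliptic curve over $\F_2$ is determined by its number of points. So
if the fibre over $0$ is smooth, its number of points determines $E/\K$.

\begin{lemma}\label{lifting}
Suppose that $Y$ lifts to $\Z/4$ and has a double fibre of type $\IIs$.
Then its generic fibre is smooth, with ordinary Jacobian.
\end{lemma}

\begin{lemma}\label{reciprocity}
Suppose that $Y$ has a fibre of type $\IIs$, multiple or not. Then the
multiplicity of any smooth fibre is prime to the multiplicities of all
the other fibres.
\end{lemma}

Lemma \ref{lifting} is proved in section \ref{proof-lifting}, using a
local result from section \ref{e8}, and Lemma \ref{reciprocity} is
proved in section \ref{proof-reciprocity}. We first deduce the theorem
from them.

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{same-type} it suffices to find the type of
$Y=\cX_{\F_2}$. This surface lifts to $\Z/4$. By Proposition \ref{no-e8}
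we may assume that it has a fibre of type $\IIs$. The multiplicity of
that fibre is $1$ or $2$.

If the fibration were quasi-elliptic, all fibres would be additive and
the type would be $(2,2,2)$. The fibre of type $\IIs$ would then be
double, contradicting Lemma \ref{lifting}. So Lemma \ref{jacobian}
applies.

If $E$ were supersingular, the fibre of type $\IIs$ would be simple by
Lemma \ref{lifting}. Both smooth rational fibres would then be multiple,
and hence triple. This contradicts Lemma \ref{reciprocity}.

So $E$ is ordinary. By Lemma \ref{reciprocity}, the fibre of type $\IIs$
and the smooth rational fibre are not both multiple. Since $r\ge2$,
exactly one of them is multiple, and so is the nodal fibre. The nodal
fibre is therefore non-split and triple. The smooth fibre then has two
points, so the other multiplicity is $2$.
\end{proof}

\section{A lifting property of the $E_8$ singularity}\label{e8}

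Let $k=\overline\F_2$ and $W_2=W(k)/4$. Let $S$ be a smooth projective
surface over $k$ containing an $E_8$ configuration
$Z=R_1\cup\dots\cup R_8$ of $(-2)$-curves. Let $\pi\colon S\to S'$
contract $Z$ to a point $P$. We write $R$ for the central curve, which
has multiplicity $6$ in the fundamental cycle.

By Artin's classification \cite{Artin}, the completed local ring at $P$
is $k[[x,y,z]]/(\Phi)$, where
\[
\Phi=y^2+x^3+z^5+\epsilon,\qquad
\epsilon\in\{0,\ xyz^3,\ xyz^2,\ yz^3,\ xyz\}.
\]
Give $x,y,z$ the weights $10,15,6$. We say that a series has weight
$\ge d$ if all its monomials do. The graded ring of the weight
filtration is a domain, so the filtration comes from a valuation. This
valuation has discrepancy zero and takes the value $6$ on the maximal
ideal, so it is the order of vanishing along $R$.

We call coordinates \emph{adapted} if they arise from Artin's by
rescaling and adding terms of higher weight. In adapted coordinates
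$\Phi$ has weight $\ge30$ and involves $y^2$ and $x^3$. Adapted
coordinates can be chosen in $\cO_{S',P}$, with $z$ any given element of
order $6$ along $R$.

Let $\cS$ be a lift of $S$ to $W_2$. Since $R^1\pi_*\cO_S=0$, the sheaf
$\pi_*\cO_\cS$ defines a flat lift $\cS'$ of $S'$. Functions on $\cS'$
extend uniquely across $P$, so $\cS'$ depends only on
$\cS\smallsetminus Z$. This section proves that $\cS'$ is equisingular
in the following sense.

\begin{lemma}\label{equisingular}
Adapted coordinates can be lifted to $\cS'$ in such a way that its
completed local ring at $P$ is $W_2[[x,y,z]]/(\Psi)$, where $\Psi$ lifts
$\Phi$ and has weight $\ge30$.
\end{lemma}

The curves $R_i$ need not lift to $\cS$. We correct this using the local
cohomology classes studied by Burns and Wahl \cite{BW}.

\begin{lemma}\label{modify}
There is a lift of $S$ that agrees with $\cS$ outside $Z$ and in which
every $R_i$ lifts to a relative Cartier divisor.
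\end{lemma}

\begin{proof}
The lifts of $S$ form a torsor under $H^1(T_S)$. Write $N_j$ for the
normal bundle of $R_j$. The obstruction to lifting $R_j$ lies in
$H^1(N_j)\cong k$. Changing the lift by $\theta\in H^1(T_S)$ changes
this obstruction by the image of $\theta$.

The bundle $T_{R_i}\otimes N_i\subset T_S(R_i)|_{R_i}$ is trivial. Let
$\theta_i\in H^1(T_S)$ be the image of a non-zero section of it under
the boundary map of
\[
0\to T_S\to T_S(R_i)\to T_S(R_i)|_{R_i}\to0 .
\]
The class $\theta_i$ vanishes outside $R_i$. Let $a_{ij}$ be its image
in $H^1(N_j)$. It suffices to show that the matrix $(a_{ij})$ is
invertible.

If $R_i$ and $R_j$ are disjoint, then $a_{ij}=0$. If they meet at a
point $q$, then $a_{ij}$ is the boundary of a non-zero element of
$N_j(q)|_q$. It is non-zero because $H^0(N_j(q))=0$.

To compute $a_{ii}$, cover $R_i$ by two charts with coordinates $(s,e)$
and $(s',e')$. We choose them so that $e$ and $e'$ define $R_i$, with
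$ss'\equiv1$ modulo $e$ and $e\equiv s'^2e'$ modulo $e'^2$. Then
$\theta_i$ is represented by $e'^{-1}\partial_{s'}-e^{-1}\partial_s$.
Applying this vector field to $e$ and restricting to $R_i$ gives
$2s'=0$. So $a_{ii}=0$.

The non-zero entries thus correspond to the edges of the $E_8$ diagram.
This tree has exactly one perfect matching, so the determinant has
exactly one non-zero term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{equisingular}]
By Lemma \ref{modify} we may assume, without changing $\cS'$, that all
the $R_i$ lift. Let $\mathcal R$ be the lift of $R$. Let $g$ be one of
$x,y,z$, and let $D$ be the part of its divisor supported on $Z$. Then
$-D$ is $\pi$-nef, so $R^1\pi_*\cO(-D)=0$ by
\cite[Theorem 12.1]{Lipman}. Hence $g$ lifts to a function vanishing on
the lift of $D$. We obtain lifts of $x,y,z$ that vanish on
$10\mathcal R$, $15\mathcal R$ and $6\mathcal R$.

Lift the non-zero coefficients of $\Phi$ to get a series
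$\widetilde\Phi$ of weight $\ge30$. Its value on the lifted coordinates
has the form $2\rho$ with $\rho\in\widehat\cO_{S',P}$, and it vanishes
on $30\mathcal R$. As $30\mathcal R$ is flat over $W_2$, the function
$\rho$ vanishes on $30R$. So $\rho$ is represented by a series of weight
$\ge30$, and we take $\Psi=\widetilde\Phi-2\rho$.
\end{proof}

\section{Proof of Lemma \ref{lifting}}\label{proof-lifting}

Let $S=\overline Y$ and let $2C$ be the fibre of type $\IIs$. Let $Z$ be
the union of the components of $C$ other than the one of multiplicity
one, and keep the notation of section \ref{e8}. The image $C'$ of $C$ is
a Cartier divisor on $S'$ with $\pi^*C'=C$. It is a cuspidal cubic with
its cusp at $P$, and $\cO_{C'}(C')$ has order two.

We shall use two properties of the local equation $\Phi$. First, the
condition $\Phi\in(x^2,y^2,z^2)$ does not depend on the coordinates,
since this ideal is the Frobenius power of the maximal ideal. (By
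Fedder's criterion it says that $P$ is not $F$-pure.) Second, in any
coordinates:
\begin{itemize}
\item[$(*)$] the quadratic part $\Phi_2$ is the square of a linear form
$y$, the cubic part $\Phi_3$ is congruent modulo $y$ to the cube of a
linear form $l$, and $\Phi_3\in(l,y^2)$ for every such $l$.
\end{itemize}
Indeed, $(*)$ holds for Artin's equations. In characteristic $2$,
substitutions tangent to the identity do not change $\Phi_3$, and
multiplication by a unit changes it only by a scalar and a multiple of
$y^2$.

\begin{lemma}\label{not-pure}
If the generic fibre of $S$ is quasi-elliptic or has supersingular
Jacobian, then $\Phi\in(x^2,y^2,z^2)$.
\end{lemma}

\begin{proof}
We work over the completed local ring $k[[t]]$ of the base, with
$\operatorname{div}t=2C'$. A line bundle of positive degree on $C'$ has
no $H^1$ on $C'$, and hence none on $S'_{k[[t]]}$. Consequently its
sections on $C'$ lift.

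Choose a horizontal divisor $\Gamma$ that meets $C'$ transversally in a
single smooth point $Q$. Lifting a section of $\cO(\Gamma+C')$ gives a
divisor $\Gamma'\sim\Gamma+C'$ that meets $C'$ in a single smooth point
$Q'$. We have $Q'\ne Q$ because $\cO_{C'}(C')$ is non-trivial. Let $z$
be a function with divisor $C'+\Gamma-\Gamma'$. The function $u=t/z^2$
has divisor $2\Gamma'-2\Gamma$. Choose $w\in H^0(\Gamma+\Gamma')$ that
is non-constant on $C'$; its restriction has simple poles at $Q$ and
$Q'$.

On $C'$, the functions $1,u,u^{-1},w$ are a basis of $H^0(2Q+2Q')$, and
$1,u,w,uw$ are a basis of $H^0(3Q+Q')$. Multiplication by $z$ identifies
$\cO(3\Gamma+\Gamma')$ with $\cO(2\Gamma+2\Gamma'-C')$. By Nakayama's
lemma, $H^0(2\Gamma+2\Gamma')$ is therefore generated over $k[[t]]$ by
$1,u,u^{-1},w,z,zu,zw,zuw$. This gives a relation
\begin{equation}\label{model}
w^2+(h_1+h_0z+h_2zu)\,w=q_0u^{-1}+q_2+q_4u+q_1z+q_3zu
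\end{equation}
with $h_i,q_i\in k[[t]]$. The poles of $w^2$ show that $q_0$ and $q_4$
are units. After rescaling $z$ and $w$ we have $q_0(0)=q_4(0)=1$.

In the same way $1,z,zu,w$ are a basis of $H^0(\Gamma+\Gamma')$. So
\eqref{model} presents the generic fibre as the double cover
\[
v^2+(h_0z^2+h_1z+h_2t)\,v=(\text{a quartic in }z),\qquad v=zw .
\]
If $h_1\ne0$, the coefficient of $v$ has two distinct zeros on the
$z$-line. The geometric generic fibre then has no cusp, so it is smooth,
and it is ordinary because the cover has two branch points. Our
hypothesis therefore gives $h_1=0$.

The curve $C'\smallsetminus\{Q,Q'\}$ now has the equation
$w^2=u^{-1}+q_2(0)+u$, so its cusp is at $u=1$. Put $\xi=u+1$ and
$\omega=w+\sqrt{q_2(0)}$. Then $\xi,\omega,z$ are coordinates at $P$,
and \eqref{model} with $t=uz^2$ is a local equation $\Phi$ of $S'$.

By $(*)$, $\Phi_2$ has no mixed terms. The coefficient of $z\omega$ is
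$h_0(0)+h_2(0)$, so $h_0(0)$ and $h_2(0)$ have a common value $c$. The
coefficient of $w$ in \eqref{model} is then $c\xi z$ modulo $z^3$. Using
$u+u^{-1}=\xi^2+\xi^3+\cdots$, we find
\[
\Phi_2=y^2\ \text{ with }\ y=\omega+\xi+\beta z,\qquad
\Phi_3=\xi^3+c\,\xi z\omega+z^2\lambda(\xi,z),
\]
for some $\beta\in k$ and some linear form $\lambda$. Eliminating
$\omega$ gives
\[
\Phi_3=\xi^3+c\,\xi^2z+z^2\lambda'(\xi,z)+c\,\xi zy
\]
with $\lambda'$ linear. By $(*)$, the part not involving $y$ is a cube,
necessarily that of $l=\xi+cz$. Modulo $l$ we are left with $c^2z^2y$,
so $(*)$ forces $c=0$.

The coefficient of $w$ in \eqref{model} is thus divisible by $z^3$.
Since $\Phi_2$ is a square, $\Phi$ contains no square-free monomial in
$\xi,\omega,z$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lifting}]
Suppose the conclusion fails, and let $\cS$ be a lift of $S$ to $W_2$.
Line bundles lift uniquely to $\cS$. Each $C_i$ has $h^0=\chi=1$ and
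$h^2=0$, so it lifts to a relative divisor. Let $\cC$ be the lift of
$C$. There is a second multiple fibre, so $2\cC$ is linearly equivalent
to a divisor disjoint from $\cC$. Hence $2\cC$ is the divisor of a
function near $\cC$.

The sheaf $\pi_*\cO(-\cC)$ is an invertible ideal on $\cS'$, and it
defines a flat lift $\cC'$ of $C'$. The same function has divisor
$2\cC'$. Thus
\begin{equation}\label{order-two}
\cO_{\cC'}(\cC')\text{ has order two and is non-trivial modulo }2 .
\end{equation}

Choose adapted coordinates in which $z$ is an equation of $C'$, and lift
them as in Lemma \ref{equisingular}. Then $\cC'$ has an equation $z=2g$,
so its completed local ring at $P$ is the quotient of $W_2[[x,y]]$ by
\[
\Psi(x,y,0)+2g(x,y,0)\,\frac{\partial\Phi}{\partial z}(x,y,0).
\]
The first term has weight $\ge30$, and the second has weight $\ge24$.
The only monomial in $x,y$ with weight between $24$ and $29$ is $xy$. It
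does not occur, since $\Phi$ has no term $xyz$ by Lemma \ref{not-pure}.
So the equation of $\cC'$ has the form $\alpha y^2+\beta x^3+\gamma x^2y$,
where $\alpha,\beta,\gamma\in W_2[[x,y]]$ and $\alpha,\beta$ are units.

Adjoining $s=y/x$ gives the ring $W_2[[s]]$, in which $x$ and $y$ are
unit multiples of $s^2$ and $s^3$. The completed local ring of $\cC'$ is
therefore $W_2+s^2W_2[[s]]$. In other words, $\cC'$ is obtained by
pinching $\bP^1_{W_2}$ along the subscheme $s^2=0$. Hence
\[
\Pic^0(\cC')\cong(W_2[s]/s^2)^\times/W_2^\times\cong W_2 ,
\]
compatibly with $\Pic^0(C')\cong k$. An element of $W_2$ that is
non-zero modulo $2$ has additive order four. This contradicts
\eqref{order-two}.
\end{proof}

\section{Proof of Lemma \ref{reciprocity}}\label{proof-reciprocity}

The proof uses the period-index obstruction, which we now recall. All
cohomology in this section is flat cohomology.

Let $E$ be an elliptic curve over a field. The group $H^1(E[n])$
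classifies torsors $T$ under $E$ together with a rational point $L$ of
$\Pic^n_T$. We write $\xi(T,L)$ for the class of such a pair. Adding a
point $P$ of $E$ to $L$ adds the Kummer class $\delta P$. The theta
group of $\cO(n\cdot0)$ is a central extension of $E[n]$ by
$\mathbb G_m$, and its $H^1$ classifies torsors with a line bundle of
degree $n$. So the connecting map $q$ from $H^1(E[n])$ to the Brauer
group vanishes on $\xi(T,L)$ exactly when $L$ comes from a line bundle.
In particular $q(\delta P)=0$. The map $q$ is a quadratic form, and up
to sign its bilinear form $\langle\ ,\ \rangle$ is the cup product for
the Weil pairing. See \cite{Zarhin,ONeil}, and \cite[\S4]{PR} for
arbitrary characteristic.

Over a local field $\K_v$, a torsor $T$ defines a character
\[
\chi_{T,v}\colon E(\K_v)\to\Q/\Z,\qquad
P\mapsto\inv_v\langle\xi(T,L),\delta P\rangle .
\]
By local duality \cite[I.3.4 and III.7.8]{Milne}, $T\mapsto\chi_{T,v}$
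is an injective homomorphism on $H^1(\K_v,E)$. Taking $L$ to be a line
bundle gives $\chi_{T,v}(P)=\inv_v q(\xi(T,L)+\delta P)$. So the kernel
of $\chi_{T,v}$ consists of the points that come from line bundles on
$T$, as observed by Lichtenbaum \cite{Lichtenbaum}.

Now let $S$ and $E$ be as in Lemma \ref{jacobian}, and let $T$ be the
generic fibre of $S$. We write $E_v$ for the special fibre of the
N\'eron model of $E$ at $v$; it is connected. If $mC$ is the fibre of
$S$ at $v$, then $C$ is irreducible or of type $\IIs$, and it has a
smooth point over the residue field. A transversal curve through this
point is a point of degree $m$ on $T_{\K_v}$. Hence
\begin{equation}\label{killed}
m\,\chi_{T,v}=0 .
\end{equation}

\begin{lemma}\label{character}
Let $mC$ be a tame multiple fibre of $S$ at a rational point $v$, and
suppose that $C$ is smooth or of type $\IIs$. Then $\chi_{T,v}$ is the
composite of the reduction map $E(\K_v)\to E_v(\F_2)$ and a character of
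order $m$.
\end{lemma}

\begin{proof}
Let $\cO_v$ be the ring of integers of $\K_v$. By tameness,
$\Pic^0_{S/\cO_v}$ is a smooth algebraic space. Its special fibre is the
identity component of the Picard scheme of $C$, because $N_C^{-j}$ has
no cohomology for $0<j<m$. The N\'eron mapping property thus gives a
homomorphism $\Pic^0(C)\to E_v(\F_2)$ between groups of the same order.
It kills $N_C$, since $\cO(C)$ is trivial on $T$. So its image $I$ has
index at least $m$.

A line bundle of degree zero on $T_{\K_v}$ extends to one of degree zero
on each component of $C$; for type $\IIs$ this holds because $E_8$ is
unimodular. The kernel of $\chi_{T,v}$ therefore lies in the preimage of
$I$. By \eqref{killed} this kernel has index at most $m$. So it equals
the preimage, and its index is $m$.
\end{proof}

We shall compare $Y$ with a Halphen surface having the same Jacobian.
Suppose that the cubic $E_0=\{\sigma=0\}$ is smooth, and let
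$b\in E_0(\F_2)$ have order $m\in\{2,3,4\}$. Contracting the zero
section of the minimal model of $E$ gives a weak del Pezzo surface $B$
of degree one. The sections of $-jK_B$ are the polynomials of weight at
most $j$ in $\sigma,x,y$, where these have weights $1,2,3$. Such a
section vanishes on the $E_8$ configuration at infinity exactly when it
has no term $\sigma^j$.

Let $H_b$ be the blow-up of $B$ at $b$. The strict transform of $E_0$ is
anticanonical, and its normal bundle has order $m$. So $|-mK_{H_b}|$ is
a genus one fibration whose only multiple fibre is $mE_0$, and this
fibre is tame \cite[Chapter V, \S6]{CD}. The $E_8$ configuration lies in
a fibre of type $\IIs$. We place these two fibres over $0$ and $\infty$.
By Lemma \ref{jacobian} and the remark after it, the generic fibre $T_b$
is a torsor under $E$. It is locally trivial at all places other than
$0$, by \eqref{killed}. The exceptional curve gives a line bundle $L_b$
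of degree $m$ on $T_b$.

\begin{lemma}\label{halphen}
Let $v=1$ if $m=3$, and let $v=\infty$ if $m$ is even. Write
$\xi(T_b,L_b)=\delta P$ over $\K_v$. Then $P$ has non-zero reduction in
$E_v(\F_2)$.
\end{lemma}

\begin{proof}
The group $E_v(\F_2)$ has order $3$ or $2$ respectively, so the
assertion does not depend on the choice of $P$. We may take $P=L_b-mQ$
for any $Q\in T_b(\K_v)$. The choice of $Q$ identifies the smooth locus
of $H_b$ over $\cO_v$ with the N\'eron model.

Suppose $m=3$. We may take $\sigma=y^2+y+x^3$ and $b=(0,0)$. The pencil
is spanned by $\sigma^3$ and
\[
y+\sigma+\sigma^2=x^3+y^4+x^6 .
\]
These give the multiple fibre and the fibre of type $\IIs$. The third
rational fibre is $y=\sigma+\sigma^2+\sigma^3$. With $w=x/\sigma$ it
becomes the smooth plane cubic
\[
w^3=1+\sigma+\sigma^3 ,
\]
on which the exceptional curve cuts out the line $\sigma=0$. The line
$w=1$ cuts out $2Q_1+Q_0$, where $Q_i$ is the point $(\sigma,w)=(i,1)$.
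Take $Q$ to be a lift of $Q_1$. Then $P$ reduces to $Q_0-Q_1\ne0$.

Suppose $m=2$. We may take $\sigma=y^2+xy+x^3+ax^2+1$ and $b=(0,1)$.
With $\eta=y+1$, the pencil is spanned by $\sigma^2$ and
\[
x+\sigma=\eta^2+x\eta+ax^2+x^3 .
\]
The strict transform of the second curve is the component of
multiplicity one in the fibre of type $\IIs$. That curve has a node at
$b$. So the exceptional curve, which is a bisection, meets the fibre in
two distinct geometric points of its smooth locus $\mathbb G_a$. The
point $P$ reduces to their sum, which is non-zero in characteristic $2$.

Suppose $m=4$. By Lemma \ref{character}, the torsors $T_b$ and $T_{2b}$
give characters of orders $4$ and $2$ of $E_0(\F_2)\cong\Z/4$. So
$2[T_b]-[T_{2b}]$ is everywhere locally trivial, and it vanishes because
$\Sha(E)=0$. Since $E(\K)=0$, the map $H^1(\K,E[2])\to H^1(\K,E)$ is
injective. Hence the map $2\colon E[4]\to E[2]$ sends $\xi(T_b,L_b)$ to
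$\xi(T_{2b},L_{2b})$. The two points $P$ therefore agree modulo
$2E(\K_v)$, and the previous case applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reciprocity}]
Place the fibre of type $\IIs$ over $\infty$. Suppose that a smooth
fibre, placed over $0$, has a multiplicity $m$ that shares a factor with
the multiplicity of another fibre, at $v$. The generic fibre $T$ of $Y$
is smooth. By Lemma \ref{jacobian} and the table in section \ref{mod2},
one of the following holds:
\begin{itemize}
\item $m=3$, and $v=1$ carries a smooth triple fibre;
\item $m\in\{2,4\}$, and $v=\infty$ carries a double fibre.
\end{itemize}
Let $n$ be the least common multiple of all the multiplicities. The
remaining rational fibre has multiplicity $1$ or $2$ if $m=3$,
multiplicity $1$ or $3$ if $m=2$, and multiplicity $1$ if $m=4$. In each
case its multiplicity is $n/m$, and this is prime to $m$.

By Lemma \ref{monoid}, $F$ is $n$ times a primitive class in $\Num Y$.
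This lattice is unimodular, so $T$ carries a line bundle $L$ of degree
$n$. Choose $b\in E_0(\F_2)$ of order $m$. The group $E_0(\F_2)$ is
cyclic and $m\le4$, so Lemma \ref{character} gives
$\chi_{T,0}=\pm\chi_{T_b,0}$. After inverting the action of $E$ on $T$
if necessary, we may assume that the sign is $+$. Put
\[
\xi=\xi(T,L),\qquad\xi'=\xi(T_b,L_b^{\otimes n/m})
\]
in $H^1(\K,E[n])$. Both come from line bundles, so
\[
q(\xi-\xi')=-\langle\xi,\xi'\rangle\in\Br\K .
\]
We compute the local invariants of this class.

At $0$ the two torsors are isomorphic. So $\xi-\xi'$ is a Kummer class,
and the invariant vanishes.

At a place $w\ne0$ we have $\xi(T_b,L_b)=\delta P_w$ for some
$P_w\in E(\K_w)$, and the invariant is $-(n/m)\,\chi_{T,w}(P_w)$. For
$w\ne v$ this vanishes by \eqref{killed}.

At $v$, the character $\chi_{T,v}$ comes from a faithful character of
$E_v(\F_2)$ by Lemma \ref{character}. The point $P_v$ has non-zero
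reduction by Lemma \ref{halphen}, and $n/m$ is prime to the order of
$E_v(\F_2)$. So the invariant at $v$ is non-zero.

We have found an element of $\Br\K$ with exactly one non-zero local
invariant. This contradicts the reciprocity law.
\end{proof}

\section{The remaining type}

The proof also describes the reduction modulo $2$ of a minimal surface
over $\Z$ of type $(2,3)$, should one exist. Its multiple fibres must be
one of the following pairs:
\begin{itemize}
\item a double $\mathrm{III}^*$ and a triple non-split $\mathrm I_2$;
\item a double $\IIs$ and a triple non-split $\mathrm I_1$;
\item a double smooth fibre with two points and a triple non-split
$\mathrm I_1$.
\end{itemize}
In each case the multiplicities are coprime and the Jacobian is
ordinary, so Lemmas \ref{lifting} and \ref{reciprocity} give no further
information.

\end{document}
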